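\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcounter{sec}
\renewcommand{\theequation}{\thesec.\arabic{equation}}
\newcommand{\sect}[1]{\refstepcounter{sec}\setcounter{equation}{0}%
\begin{center}{\sc \thesec. #1}\end{center}}
\newcommand{\st}[1]{\par\medskip{\sc #1.}\ }
\newcommand{\pf}{\par\smallskip\noindent{\it Proof.}\ }
\newcommand{\qed}{\hfill$\Box$\par\medskip}
\newcommand{\ii}{{\rm i}}
\newcommand{\F}{{\bf F}}
\newcommand{\E}{{\bf E}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\begin{center}
{\bf COLORED WORDS, FILTERS AND\\
SPHERICAL SUMMATION ON FREE GROUPS}\\[20pt]
Claude. Autonomous unpublished manuscript\\[20pt]
\end{center}

\begin{abstract}
We determine the growth of the {\it spherical partial sums} on the
noncommutative $L_p$-spaces of a free group of rank at least two.
For $1<p<\infty$, the norm and the completely bounded norm of the
projection onto words of length at most $n$ are both of order
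$n^{\sigma(p)}$, where $\sigma(p)=\max\{t,3t-1/2\}$ and $t=|1/2-1/p|$.
Thus norm convergence of Fourier series holds only for $p=2$, which
settles the range of $p$ between $3/2$ and $3$ left open by Bo\.zejko
and Fendler. The number $\sigma(p)$ is also the critical index of the
Riesz means. The associated {\it Schur multipliers}, however, are
completely bounded on the Schatten $p$-class, uniformly in $n$. Hence
Fourier--Schur transference fails, for every $p\neq 2$ in $(1,\infty)$,
on every discrete group with a nonabelian free subgroup. The proofs
use colors and filters resembling those of Lenczewski's tensor model of freeness.\\[5pt]
Mathematics Subject Classification (2020): 46L52, 43A22, 46L07, 46L54
\end{abstract}

\sect{Introduction}

The subject of this paper is the convergence of Fourier series on the
free group $\F_r$, $2\leq r\leq\infty$. Let $\lambda$ be the left regular
representation, and let $L_p=L_p(\widehat{\F}_r)$ be the noncommutative
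$L_p$-space of the group von Neumann algebra with its trace $\tau$.
For $x=\sum_g x(g)\lambda(g)$ put
$$
P_nx=\sum_{|g|=n}x(g)\lambda(g),\qquad
S_nx=\sum_{|g|\leq n}x(g)\lambda(g),
$$
where $|g|$ is the word length. For which $p$ does $S_nx\to x$ hold for
all $x\in L_p$? On ${\bf Z}$ the answer is $1<p<\infty$, by the theorem of
M.~Riesz. For Euclidean balls in higher dimensions it is $p=2$, by the
theorem of Fefferman [6].

Bo\.zejko and Fendler [3] proved that on free groups convergence fails
for $p<3/2$ and for $p>3$. They used radial elements, whose Fourier
series are expansions in orthogonal polynomials of one variable. These
expansions converge for $3/2<p<3$, and to our knowledge the problem for
general $x$ has remained open in this range. As for upper estimates,
Haagerup's inequality [8] and the results of Ricard and Xu [17] give
linear growth for $p=\infty$, hence the bound $Cn^{|1-2/p|}$ by
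interpolation. Completely bounded radial multipliers for $p=\infty$ are
characterized in [9]; for summation methods, see [14].

We show that, for $1<p<\infty$,
\begin{equation}\label{main}
\|S_n:L_p\to L_p\|\asymp n^{\sigma(p)},\qquad
\sigma(p)=\max\Big\{\Big|\frac12-\frac1p\Big|,\
3\Big|\frac12-\frac1p\Big|-\frac12\Big\}.
\end{equation}
The same holds for $P_n$ and for the completely bounded norms. In
particular, convergence fails for every $p\neq2$. Moreover, the Riesz
means of order $\alpha$ converge if $\alpha>\sigma(p)$ and are unbounded
if $\alpha<\sigma(p)$. For $p\geq 2$, the number $\sigma(p)$ happens to be
Sogge's exponent for spectral clusters in dimension three [18].

Our terminology comes from Lenczewski's work on filtered random variables
[12]. He embeds the free Fock space in a symmetric one by giving the
$k$-th particle the {\it color} $k$. A free creation operator then takes
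the form
\begin{equation}\label{len}
\sum_k a^*(f\otimes e_k)\,(P^{(k)}-P^{(k-1)}),
\end{equation}
a sum of boson operators cut down by differences of nested projections,
which filter the colors. We need no theorem of [12], but we use
colors twice.

First, we give the $k$-th letter of a reduced word the color $k$. A radial
multiplier then has an expansion like (\ref{len}), with multipliers of
the group ${\bf Z}$ in place of the boson operators. This leads to the
upper estimate in (\ref{main}).

Second, each color can be rotated separately. We rotate the color $k$ by
the angle $k\omega$ and apply this to the normalized sum of all words of
length $n$. For every $\omega$, the resulting {\it colored sphere} $Y$
satisfies
$$
P_n(YY^*Y)=c_nY,\qquad c_n\asymp n.
$$
If $\omega$ is at least of order $n^{-1/2}$, oscillation makes the other
components of $YY^*Y$ small. If $\omega$ is at most a small multiple of
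$n^{-1/2}$, the classical Wronskian identity for Chebyshev polynomials
survives approximately and keeps $\|Y\|_1$ away from zero. The two
conditions are compatible, and together they give the lower estimate
for $4/3\leq p\leq4$.

The expansion in filters also answers a second question. A function $f$
on a discrete group defines a Fourier multiplier on $L_p$ and a Schur
multiplier, with symbol $f(u^{-1}v)$, on the Schatten $p$-class. Their
completely bounded norms agree if $p=\infty$ [2], and for all $p$ if the
group is amenable, as shown by Neuwirth and Ricard [15] and extended by
Caspers and de la Salle [4]. Those papers leave the nonamenable case
open, and we know of no earlier counterexample. We prove that the Schur
multipliers associated with $S_n$ are uniformly completely bounded for
$1<p<\infty$. By (\ref{main}), the two norms are not even equivalent when
$p\neq 2$.

Section 2 contains the expansion in filters, and Section 3 the upper
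estimates. The combinatorics of colored spheres is worked out in
Section 4 and their Wronskian in Section 5. Formula (\ref{main}) and its
consequences are proved in Section 6. Schur multipliers are treated in
Section 7.

We write $A\lesssim B$ if $A\leq CB$ with an absolute constant $C$, and
indicate any dependence of $C$ on parameters by subscripts. The norm of
a map $T$ on $L_p$ is denoted $\|T\|_p$. The supremum over $N$ of the norms
of ${\rm id}_{M_N}\otimes T$ on the $L_p$-spaces of ${\rm Tr}\otimes\tau$ is
denoted $\|T\|_{p,cb}$. The same notation is used for Schatten classes.

\sect{Colors and filters}

Here we express radial multipliers on $G=\F_r$ through multipliers on
${\bf Z}$. The generators of $G$ and their inverses are called
{\it letters}. The neutral element is $e$, and $G_n=\{g:|g|=n\}$. We
regard $G$ as the vertex set of its Cayley tree, with the distance
$d(u,v)=|u^{-1}v|$. If $(u|v)$ is the length of the longest common
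initial segment of the reduced words $u$ and $v$, then
\begin{equation}\label{dist}
d(u,v)=|u|+|v|-2(u|v).
\end{equation}

\st{Definition 2.1}
The $k$-th letter of a reduced word has {\it color} $k$. The $k$-th
{\it filter} is the map
$$
\Pi_kX=\sum_{w\in G_k}p_wXp_w,\qquad X\in B(\ell_2(G)),\quad k\geq0,
$$
where $p_w$ is the projection onto the span of the words beginning
with $w$.
\medskip

Thus $\Pi_k$ is a complete contraction, $\Pi_0={\rm id}$, and $\Pi_k$ is
the Schur multiplier whose symbol is the indicator of $(u|v)\geq k$.

For $\varphi:{\bf Z}\to{\bf R}$, let $T_\varphi$ be the Fourier multiplier
$\lambda(g)\mapsto\varphi(|g|)\lambda(g)$. Let $M_\varphi$ and
$H_k^\varphi$ be the Schur multipliers with symbols
$$
\varphi(d(u,v))\qquad{\rm and}\qquad\varphi(|u|+|v|-2k),
$$
respectively. The matrix of $x$ in the basis $(\delta_{u^{-1}})_{u\in G}$
is $[x(u^{-1}v)]$. In this basis $T_\varphi$ is the restriction of
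$M_\varphi$ to the group von Neumann algebra. Since $|g|=|g^{-1}|$,
duality shows that the norms of $T_\varphi$ for conjugate exponents are
equal. The same is true of $M_\varphi$ and of the completely bounded
norms.

\st{Proposition 2.2}
{\it We have, entry by entry,}
\begin{equation}\label{exp}
M_\varphi=\sum_{k\geq0}H_k^\varphi(\Pi_k-\Pi_{k+1})
=H_0^\varphi+\sum_{k\geq1}(H_k^\varphi-H_{k-1}^\varphi)\Pi_k .
\end{equation}
\pf
The symbol of $\Pi_k-\Pi_{k+1}$ is the indicator of $(u|v)=k$, so the
first equality is (\ref{dist}). At each entry the sum is finite, and
summation by parts gives the second one. \qed

For $p=\infty$, differences of step two, as on the right of (\ref{exp}),
are also the basis of the characterization in [9].

\sect{Upper estimates}

We next estimate multipliers which are smooth at a given scale. Write
$\nabla\varphi(k)=\varphi(k+1)-\varphi(k)$.

\st{Definition 3.1}
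Let $\delta\geq1$ be an integer. A function $\varphi:{\bf Z}\to{\bf R}$
is a {\it $\delta$-bump} if it is supported in an interval of length
$2\delta$ and $|\nabla^j\varphi|\leq\delta^{-j}$ for $j=0,1,2$.
\medskip

For fixed $\delta$ and $b=0,1,2,\ldots$, let $Q_b$ be the projection of
$\ell_2(G)=L_2$ onto the span of the words with
$b\delta\leq|g|<(b+1)\delta$. Throughout this section, operators may
have coefficients in $M_N$. No constant depends on $N$ or on $r$.

\st{Lemma 3.2}
{\it If $\varphi$ is a $\delta$-bump, then
$\|Q_bM_\varphi(X)Q_{b'}\|\lesssim\|X\|$ for all $b,b'$ and all bounded
operators $X$.}
\pf
For finitely supported $f:{\bf Z}\to{\bf R}$, let $\|f\|_A$ be the norm of
its Fourier transform in $L_1([-\pi,\pi],d\theta/2\pi)$. By Fourier
inversion, the Schur multiplier with symbol $f(|u|+|v|-2k)$ is an
integral of two-sided multiplications by diagonal unitaries, and its
completely bounded norm is at most $\|f\|_A$. The Cauchy--Schwarz
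inequality on $|\theta|\leq1/\delta$ and on $|\theta|>1/\delta$ gives
$$
\|f\|_A\lesssim\delta^{-1/2}\|f\|_{\ell_2}
+\delta^{1/2}\|\nabla f\|_{\ell_2}.
$$
Hence $\|\varphi\|_A\lesssim1$ and $\|\nabla\varphi\|_A\lesssim1/\delta$.
So the first term on the right of (\ref{exp}) has completely bounded norm
$O(1)$, and each of the others has completely bounded norm $O(1/\delta)$.

On the block $(b,b')$ the number $|u|+|v|$ stays in an interval of length
$2\delta$. The symbol of $H_k^\varphi-H_{k-1}^\varphi$ therefore vanishes
on this block for all but $O(\delta)$ values of $k$. \qed

\st{Proposition 3.3}
{\it Let $\varphi$ be a $\delta$-bump which vanishes on $(n,\infty)$, where
$n\geq 0$. Then, for $1<p<\infty$,}
$$
\|T_\varphi\|_{p,cb}\lesssim(1+n/\delta)^{\sigma(p)}.
$$
\pf
Put $T=T_\varphi$ and $L=1+n/\delta$. By duality and interpolation it
suffices to obtain the bounds $1$, $CL^{1/4}$ and $CL$ for $p=2$, $4$ and
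$\infty$. The first is Plancherel's theorem.

The block $Q_b(Tx)Q_{b'}$ vanishes unless $|b-b'|\leq L$. By Lemma 3.2,
the sum of the blocks with a fixed value of $b-b'$ has norm
$O(\|x\|_\infty)$. This gives the bound for $p=\infty$.

For $p=4$ consider the bilinear maps with values in $L_2$ given by
$$
B_b(x,x')=Q_b(Tx\cdot Tx').
$$
The vector $Tx'$ lies in the sum of the ranges of at most three
projections $Q_{b'}$. Lemma 3.2 thus gives
$\|B_b(x,x')\|_2\lesssim\|x\|_\infty\|x'\|_2$. Since
$B_b(x,x')^*=B_b(x'^*,x^*)$, we also have
$\|B_b(x,x')\|_2\lesssim\|x\|_2\|x'\|_\infty$. Bilinear complex
interpolation [1, Theorem 4.4.1] yields
$$
\|B_b(x,x')\|_2\lesssim\|x\|_4\|x'\|_4 .
$$
Finally, $B_b=0$ for $b\delta>2n$, so that
$$
\|Tx\|_4^4=\|(Tx)^*Tx\|_2^2=\sum_b\|B_b(x^*,x)\|_2^2\lesssim L\|x\|_4^4 .
$$
\qed

\sect{Combinatorics of colored spheres}

In this section and the next one $G=\F_2$, so that $|G_n|=4\cdot3^{n-1}$
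for $n\geq1$. Let $\eps:G\to{\bf Z}$ be the homomorphism which sends the
two generators to $1$ and $2$. It takes the distinct values $\pm1,\pm2$
on the four letters.

\st{Definition 4.1}
For a reduced word $g=g_1\ldots g_n$ put $A(g)=\sum_{k=1}^nk\,\eps(g_k)$.
The {\it colored sphere} of radius $n$ and angle $\omega\geq0$ is
$$
Y_n=3^{-n/2}\sum_{g\in G_n}\exp(\ii\omega A(g))\,\lambda(g).
$$

We shall control oscillating sums by the following lemma. Put
$\gamma(\theta)=\theta^2/16$ for $|\theta|\leq1/2$, and $\gamma(\theta)=0$
otherwise.

\st{Lemma 4.2}
{\it Let $g$ be uniformly distributed on $G_l$, let
$J\subseteq\{1,\ldots,l\}$, and let $\theta_t$ be real numbers. Then}
$$
\Big|\,\E\Big[\exp\Big(\ii\sum_{t\in J}\theta_t\eps(g_t)\Big)\,\Big|\,
g_t,\ t\notin J\Big]\Big|\leq\exp\Big(-\sum_{t\in J}\gamma(\theta_t)\Big).
$$
\pf
Let $J'$ be the even or the odd part of $J$, whichever carries at least
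half of $\sum_{t\in J}\gamma(\theta_t)$. Condition on all letters outside
$J'$. The remaining letters are then independent, and each is uniformly
distributed on a set of at least two letters. Two independent copies
$h,h'$ of such a letter satisfy $1\leq|\eps(h)-\eps(h')|\leq4$ with
probability at least $1/2$. For $|\theta|\leq1/2$ this gives
$$
|\E\exp(\ii\theta\eps(h))|^2=\E\cos\big(\theta(\eps(h)-\eps(h'))\big)
\leq\frac{1+\cos\theta}2\leq\exp(-\theta^2/4).
$$
Each $t\in J'$ thus contributes a factor of modulus at most
$\exp(-2\gamma(\theta_t))$. \qed

We now compute the coefficients of
$$
z=3^{3n/2}\,Y_nY_n^*Y_n,\qquad n\geq2 .
$$
They vanish unless $|g|\leq3n$ and $|g|\equiv n$ modulo $2$.

\st{Proposition 4.3}
{\it {\rm (i)} If $|g|=n$, then $z(g)=N_n\exp(\ii\omega A(g))$, where
$N_n$ depends only on $n$ and $N_n\asymp n3^n$.

{\rm (ii)} If $|g|=n+2a$ with $1\leq a\leq n$, then
$$
z(g)=\sum_{j=a}^nc_{a,j}\exp\Big(\ii\omega\sum_th_j(t)\eps(g_t)\Big),
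\qquad
h_j(t)=\begin{cases}t,&t\leq j,\\ 2j+1-t,&j<t\leq j+a,\\
t-2a,&t>j+a,\end{cases}
$$
where the numbers $0\leq c_{a,j}\leq3^{n-a}$ do not depend on $g$.

{\rm (iii)} If $|g|=n-2a$ with $1\leq a\leq n/2$, then
$$
z(g)=2\cdot3^{n-1}\sum_{j=0}^{n-2a}R_j(g)
\exp\Big(\ii\omega A(g)+2\ii a\omega\sum_{t>j}\eps(g_t)\Big),
$$
where
$$
R_j(g)=\sum_{w\in G_a,\ w_1\neq g_j^{-1},\,g_{j+1}}
\exp\Big(-\ii\omega\sum_{t=1}^a(2a+1-2t)\eps(w_t)\Big)
$$
and a condition involving a nonexistent letter is omitted.}
\pf
We have
\begin{equation}\label{cube}
z(g)=\sum_{u,v}\exp\big(\ii\omega[A(u)-A(v^{-1}u)+A(v^{-1}g)]\big),
\end{equation}
the sum being over $u,v$ with $d(e,u)=d(v,u)=d(v,g)=n$. Here $A(v^{-1}u)$
is a sum over the edges of the geodesic $v\to u$. The $k$-th edge has
color $k$ and contributes $k$ times the value of $\eps$ on its label.
Reversing an edge changes the sign of that value.

The subtree spanned by four vertices is an edge-disjoint union of a
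{\it bridge} of length $c\geq0$ and four {\it legs}, possibly trivial, two
at each end of the bridge. This splits the vertices into two pairs. Of
the three sums
$$
d(e,u)+d(v,g)=2n,\qquad d(e,g)+d(u,v)=|g|+n,\qquad d(e,v)+d(u,g),
$$
the one corresponding to the splitting is smaller by $2c$ than the other
two, which are equal.

(i) The first two sums are equal, so the splitting can be taken to be
$\{e,v\},\{u,g\}$. The legs of $e$ and $v$ have a common length $j$, and
those of $u$ and $g$ have length $n-c-j$. Each edge has the same color
and direction in all geodesics from $\{e,v\}$ to $\{u,g\}$ which contain
it. The bracket in (\ref{cube}) therefore equals $A(g)$.

The number $N_n$ of pairs $(u,v)$ does not depend on $g$, by homogeneity
of the tree. For given $c$ and $j$ there are $O(3^{n-c})$ pairs. For
$c=0$ and $1\leq j\leq n-1$ there are $2\cdot3^{n-2}$ of them. Hence
$N_n\asymp n3^n$.

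(ii) The splitting is $\{e,u\},\{v,g\}$ and $c=a$. The bridge consists of
the edges labelled $g_{j+1},\ldots,g_{j+a}$ for some $j$. The legs of $u$
and $v$ have lengths $n-j$ and $j-a$, so $a\leq j\leq n$. They start at
distinct interior vertices of $[e,g]$. Their number $c_{a,j}$ is thus
independent of $g$ and at most $3^{n-a}$.

The leg of $u$ has the same colors in $e\to u$ and $v\to u$. The leg of
$v$ has the same colors in $v\to u$ and $v\to g$. Both cancel in
(\ref{cube}). The letter $g_t$ has color $t$ in $e\to u$ if $t\leq j$, and
color $t-2a$ in $v\to g$ if $t>j+a$. For the remaining $t$, its inverse
has color $2j+1-t$ in $v\to u$.

(iii) The splitting is $\{e,g\},\{u,v\}$ and $c=a$. The bridge leaves
$[e,g]$ at some distance $j$ from $e$, and its label $w$ is as in the
definition of $R_j(g)$. The legs of $u$ and $v$ have the positive lengths
$n-j-a$ and $j+a$. They can be chosen in $6\cdot3^{n-2}$ ways, and they
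cancel as in (ii). The letter $w_t$ has color $j+t$ in $e\to u$, and its
inverse has color $j+2a+1-t$ in $v\to g$. Finally, $g_t$ has color $t$ in
$e\to u$ if $t\leq j$, and color $t+2a$ in $v\to g$ if $t>j$. \qed

\st{Corollary 4.4}
{\it Let $n\geq2$. For all $\omega\geq 0$ and $1\leq q<\infty$,
\begin{equation}\label{test}
\|P_n\|_q\gtrsim\frac{n\,\|Y_n\|_1}{\|Y_n\|_{3q}^3},\qquad
\|Y_n\|_4^4\lesssim n .
\end{equation}
There is an absolute constant $c>0$ such that, for $0<\omega\leq1/8$,}
\begin{equation}\label{six}
\|Y_n\|_6^6\lesssim n\big(n+\omega^{-2}+n^2\exp(-c/\omega)\big).
\end{equation}
\pf
By (i), $P_n(Y_nY_n^*Y_n)=3^{-n}N_nY_n$. Since
$\|Y_nY_n^*Y_n\|_q=\|Y_n\|_{3q}^3$ and $\|Y_n\|_q\geq\|Y_n\|_1$, we get the
first inequality. Taking the scalar product with $Y_n$ gives the second.

For (\ref{six}) we use $\|Y_n\|_6^6=3^{-3n}\sum_l\|P_lz\|_2^2$. The term
$l=n$ contributes $O(n^2)$. For integers $b,d\geq0$ put
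$$
K(b,d)=\exp\Big(-\sum_{t=1}^b\gamma((2t-1)\omega)-d\,\gamma(2b\omega)\Big).
$$
In case (ii), consider two indices $j$ and $j+s$ with $s\geq0$. Put
$b=\min\{a,s\}$ and $d=|a-s|$. Starting at $t=j+1$, the difference
$h_{j+s}(t)-h_j(t)$ takes the values $1,3,\ldots,2b-1$, and then $d$ times
the value $2b$. We expand $|z(g)|^2$ and average over $G_{n+2a}$ by
Lemma 4.2. This gives
$$
\|P_{n+2a}z\|_2^2\lesssim3^{n+2a}\,3^{2n-2a}\,n
\sum_{s=0}^nK(\min\{a,s\},|a-s|).
$$
In case (iii), Lemma 4.2 applied to $w$, conditionally on $w_1$, gives
$|R_j(g)|\lesssim3^aK(a,0)$. Moreover, $R_j(g)$ depends only on $g_j$ and
$g_{j+1}$. To the term of $|z(g)|^2$ with indices $j$ and $j+s$ we apply
Lemma 4.2 with $J=\{j+2,\ldots,j+s-1\}$. Since $\gamma$ is bounded, we get
$$
\|P_{n-2a}z\|_2^2\lesssim3^{n-2a}\,3^{2n}\,3^{2a}\,n\sum_{s=0}^nK(a,s).
$$
The map $(a,s)\mapsto(\min\{a,s\},|a-s|)$ is at most two-to-one.
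Therefore
$$
\|Y_n\|_6^6\lesssim n^2+n\sum_{b,d=0}^nK(b,d).
$$
In the last sum, the terms with $b=0$ add up to $n+1$. If
$1\leq b\leq1/(4\omega)$, the geometric series in $d$ is
$O((b\omega)^{-2})$, and these $b$ contribute $O(\omega^{-2})$ in total.
If $b>1/(4\omega)$, the terms with $t\leq1/(4\omega)$ in the definition
of $K$ show that $K(b,d)\leq\exp(-c/\omega)$. \qed

\sect{The Wronskian}

To use (\ref{test}) we need a lower bound for $\|Y_n\|_1$. Our model is
the identity $U_nU_{n-2}-U_{n-1}^2=-1$ for the Chebyshev polynomials of
the second kind, which prevents two consecutive polynomials from being
small together.

For a letter $h$ and $k\geq1$, let $f_k(h)$ be the average of
$\exp(\ii\omega\eps(w))$ over the $3^{k-1}$ words $w\in G_k$ beginning
with $h$.

\st{Lemma 5.1}
{\it For all letters $h,h'$ and all $k\geq1$,}
$$
\overline{f_k(h)}=f_k(h^{-1}),\qquad|f_k(h)-f_k(h')|\leq6\omega,\qquad
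|f_k(h)-1|\lesssim\omega+k\omega^2 .
$$
\pf
The first formula comes from the automorphism which inverts both
generators. Next,
$$
f_{k+1}(h)=\exp(\ii\omega\eps(h))\,\widetilde f_k(h),\qquad
\widetilde f_k(h)=\frac13\sum_{h'\neq h^{-1}}f_k(h').
$$
So $o_k=\max_{h,h'}|f_k(h)-f_k(h')|$ satisfies $o_1\leq4\omega$ and
$o_{k+1}\leq4\omega+o_k/3$. This proves the second assertion.

Let $\mu_k$ be the common mean of $f_k$ and $\widetilde f_k$ over the
four letters. Since $\widetilde f_k(h)=\mu_k+O(\omega)$ and
$\sum_h\eps(h)=0$,
$$
\mu_{k+1}-\mu_k=\frac14\sum_h\big(\exp(\ii\omega\eps(h))-1\big)
\widetilde f_k(h)=O(\omega^2).
$$
Also $\mu_1=1+O(\omega^2)$, and the third assertion follows. \qed

Let $\chi_n=\sum_{g\in G_n}\lambda(g)$. Let $Z_n$ be defined like $Y_n$,
but with $A(g)+\eps(g)$ in place of $A(g)$. In other words, the colors in
$Z_n$ begin with $2$.

\st{Proposition 5.2}
{\it Let $n\geq4$, $0\leq\omega\leq n^{-1/2}$ and
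$W=9(Y_nZ_{n-2}^*-Y_{n-1}Z_{n-1}^*)$. Then}
$$
\|W-(\chi_2-12)\|_2\lesssim\omega\sqrt n .
$$
\pf
Only words $g$ of length $2m$, $0\leq m\leq n-1$, occur in $W$. In either
product, $g$ arises as $uv^{-1}$, where $u$ and $v$ have a maximal common
final segment $w$ of length $k=n-1-m$.

The first product contributes only if $m\geq1$, and then
$$
u=g_1\ldots g_{m+1}w,\qquad v=g_{2m}^{-1}\ldots g_{m+2}^{-1}w .
$$
The letter $w_t$ has color $m+1+t$ in $u$ and shifted color $m+t$ in $v$.
In the second product
$$
u=g_1\ldots g_mw,\qquad v=g_{2m}^{-1}\ldots g_{m+1}^{-1}w ,
$$
and these two colors are $m+t$ and $m+1+t$. In both products the
coefficient of $\eps(g_t)$ in the phase is $\min\{t,2m+2-t\}$. Hence
\begin{equation}\label{wr}
W(g)=3^{3-n}\zeta(g)\Big(\sum_{w\in I}\exp(\ii\omega\eps(w))
-\sum_{w\in I'}\exp(-\ii\omega\eps(w))\Big),
\end{equation}
where $\zeta(g)=\exp(\ii\omega\sum_t\min\{t,2m+2-t\}\eps(g_t))$ and
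$$
I=\{w\in G_k:w_1\neq g_{m+1}^{-1},g_{m+2}\},\qquad
I'=\{w\in G_k:w_1\neq g_m^{-1},g_{m+1}\}.
$$
Conditions involving nonexistent letters are omitted, except that
$I=\emptyset$ for $m=0$.

If $m=n-1$, both sums equal $1$ and $W(g)=0$. If $2\leq m\leq n-2$, each
of $I$ and $I'$ allows exactly two first letters. By the first two
assertions of Lemma 5.1, the bracket in (\ref{wr}) is then
$O(3^k\omega)$, so $|W(g)|\lesssim3^{-m}\omega$. It follows that
$$
\sum_{m\geq2}\|P_{2m}W\|_2^2\lesssim n\omega^2 .
$$
For the two remaining values of $m$ we use $f_k(h)=1+O(\omega\sqrt n)$.
If $m=1$, the sets $I$ and $I'$ allow three and two first letters,
respectively, and $\zeta(g)=1+O(\omega)$. Thus $W(g)=1+O(\omega\sqrt n)$.
If $m=0$, then $I'=G_{n-1}$ and $W(e)=-12+O(\omega\sqrt n)$. \qed

\st{Corollary 5.3}
{\it There is an absolute constant $\kappa\in(0,1/8]$ such that, for
$n\geq4$ and $\omega=\kappa n^{-1/2}$,}
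$$
\max\{\|Y_n\|_1,\|Y_{n-1}\|_1\}\gtrsim1 .
$$
\pf
Put $\nu(x)=\tau(|x|^{1/2})$. We have $\nu(x)\leq\|x\|_2^{1/2}$. By the
triangle and H\"older inequalities for exponents below one [5],
$$
\nu(x+x')\leq\nu(x)+\nu(x'),\qquad
\nu(xx')\leq\|x\|_1^{1/2}\|x'\|_1^{1/2}.
$$
The number $\nu_0=\nu(\chi_2-12)$ is a positive absolute constant. By
Proposition 5.2 we can fix $\kappa$ so that
$\nu(W-(\chi_2-12))\leq\nu_0/2$. Since
$\|Z_k\|_1\leq\|Z_k\|_2\leq2$ for all $k$, we obtain
$$
\nu_0/2\leq\nu(W)\lesssim\|Y_n\|_1^{1/2}+\|Y_{n-1}\|_1^{1/2}.
$$
\qed

\sect{Spherical summation}

We can now prove (\ref{main}). Corollary 5.3 yields a lower bound for one
of any two consecutive radii, which is already enough for divergence.
To reach every radius we use a theorem of Mei and Ricard [13]: for
$1<p<\infty$, the projection onto the span of the reduced words beginning
with a given letter is bounded on $L_p$. By taking adjoints, so is the
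projection $\rho_h$ onto the span of the words ending with the letter $h$.

\st{Lemma 6.1}
{\it On $\F_2$, for $1<p<\infty$ and $n\geq1$,}
$$
\|P_{n-1}\|_p\lesssim_p\|P_n\|_p\lesssim_p\|S_n\|_p .
$$
\pf
Put $\varphi^+(k)=\varphi(k+1)$. If $g$ ends with $h$, then $|gh|=|g|+1$.
Hence
$$
T_{\varphi^+}x=\varphi(1)\tau(x)1+
\sum_hT_\varphi\big(\rho_h(x)\lambda(h)\big)\lambda(h)^*,
$$
and so $\|T_{\varphi^+}\|_p\lesssim_p\|T_\varphi\|_p$. This gives the first
inequality, and also $\|S_{n-1}\|_p\lesssim_p\|S_n\|_p$. The second
inequality follows since $P_n=S_n-S_{n-1}$. \qed

For $\alpha\geq0$ define the {\it Riesz means}
$$
S_n^\alpha=\sum_{k=0}^n\Big(1-\frac k{n+1}\Big)^\alpha P_k ,
$$
so that $S_n^0=S_n$. Fix a smooth real function $\psi$ supported in
$[1/2,2]$ such that $\sum_{j\in{\bf Z}}\psi(2^{-j}t)=1$ for $t>0$, and put
$\psi_\alpha(t)=t^\alpha\psi(t)$. For $k\geq0$ the symbol of $S_n^\alpha$
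equals
$$
\sum_{1\leq2^j\leq2(n+1)}\Big(\frac{2^j}{n+1}\Big)^\alpha
\psi_\alpha\big(2^{-j}(n+1-k)\big).
$$
Up to a constant depending only on $\alpha$, the last factor is a
$2^j$-bump which vanishes for $k>n$. Proposition 3.3 gives, for $n\geq1$,
\begin{equation}\label{riesz}
\|S_n^\alpha\|_{p,cb}\lesssim_\alpha
\sum_{1\leq2^j\leq4n}(n/2^j)^{\sigma(p)-\alpha}.
\end{equation}

\st{Theorem 6.2} ({\sc Spherical partial sums})
{\it Let $1<p<\infty$. There are constants $c_p,C_p>0$ such that, for
$2\leq r\leq\infty$, $n\geq1$ and $T\in\{P_n,S_n\}$, we have on
$L_p(\widehat{\F}_r)$}
$$
c_p\,n^{\sigma(p)}\leq\|T\|_p\leq\|T\|_{p,cb}\leq C_p\,n^{\sigma(p)} .
$$
\pf
The case $p=2$ is trivial. For $p\neq2$ we have $\sigma(p)>0$, and the
upper estimate follows from (\ref{riesz}) with $\alpha=0$.

The inclusion $\F_2\subseteq\F_r$ preserves lengths and $L_p$-norms. By
duality and Lemma 6.1, it therefore remains to show that on $\F_2$
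\begin{equation}\label{goal}
\max\{\|P_n\|_q,\|P_{n-1}\|_q\}\gtrsim_qn^{\sigma(q)},\qquad1<q<2 .
\end{equation}
We may assume that $n\geq4$, since a nonzero projection has norm at
least one.

Suppose first that $4/3\leq q<2$. Take $\omega=\kappa n^{-1/2}$ and, by
Corollary 5.3, choose $k\in\{n-1,n\}$ with $\|Y_k\|_1\gtrsim1$. By
Corollary 4.4,
$$
\|Y_k\|_s\lesssim n^{1/2-1/s}
$$
for $s=4$ and $s=6$. By H\"older's inequality this also holds for $s=3q$.
Now (\ref{test}) gives
$$
\|P_k\|_q\gtrsim\frac n{n^{3/2-1/q}}=n^{1/q-1/2}=n^{\sigma(q)} .
$$

Suppose next that $1<q<4/3$. Here radial elements suffice, as in [3], and
we take $\omega=0$. By Kesten's formula [11], $\chi_1$ has the law of
$2\sqrt3\cos\theta$, where $\theta\in[0,\pi]$ has the density
$(6/\pi)\sin^2\theta/(4-3\cos^2\theta)$. The relations
$\chi_1^2=\chi_2+4$ and $\chi_1\chi_k=\chi_{k+1}+3\chi_{k-1}$, $k\geq2$,
give
$$
Y_n=\frac{\sin(n+1)\theta-\frac13\sin(n-1)\theta}{\sin\theta},
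\qquad|Y_n|\lesssim\min\{n,1/\sin\theta\}.
$$
Therefore $\|Y_n\|_{3q}^3\lesssim_qn^{3-3/q}$ and $\|Y_n\|_{5/2}\lesssim1$.
As $\|Y_n\|_2\geq1$, the latter bound and H\"older's inequality give
$\|Y_n\|_1\gtrsim1$. By (\ref{test}),
$\|P_n\|_q\gtrsim_qn^{3/q-2}=n^{\sigma(q)}$. This proves (\ref{goal}).
\qed

\st{Corollary 6.3}
{\it Let $2\leq r\leq\infty$ and $1<p<\infty$. Then $S_nx\to x$ for all
$x\in L_p(\widehat{\F}_r)$ if and only if $p=2$.}
\pf
For $p\neq2$, apply Theorem 6.2 and the uniform boundedness principle.
\qed

\st{Theorem 6.4} ({\sc Critical index})
{\it Let $2\leq r\leq\infty$ and $1<p<\infty$. If $\alpha>\sigma(p)$, then
$\sup_n\|S_n^\alpha\|_{p,cb}<\infty$ and $S_n^\alpha x\to x$ for all
$x\in L_p$. If $0\leq\alpha<\sigma(p)$, then
$\sup_n\|S_n^\alpha\|_p=\infty$.}
\pf
The first part follows from (\ref{riesz}) and the density of finitely
supported elements.

In the second part we may assume that $0<\alpha<1$, since $\sigma(p)<1$
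and $\alpha=0$ is covered by Theorem 6.2. Put $D_0=P_0$ and
$$
D_n=(n+1)^\alpha S_n^\alpha-n^\alpha S_{n-1}^\alpha
=\sum_{k=0}^na_{n-k}P_k,\qquad
a_j=\alpha\int_0^1(j+t)^{\alpha-1}dt .
$$
The sequence $(a_j)$ is positive, bounded and log-convex, and $a_0=1$. By
Kaluza's theorem [10],
$$
\Big(\sum_{j\geq0}a_js^j\Big)^{-1}=1-\sum_{j\geq1}b_js^j,\qquad
0\leq b_j\leq a_j .
$$
The left side is positive for $0<s<1$, so $\sum_jb_j\leq1$. From
$P_n=D_n-\sum_{j=1}^nb_jD_{n-j}$ we get
$$
\|P_n\|_p\leq4(n+1)^\alpha\sup_k\|S_k^\alpha\|_p .
$$
By Theorem 6.2 the supremum is infinite. \qed

{\it Remark.}
At $\alpha=\sigma(p)>0$, estimate (\ref{riesz}) gives the bound $O(\log n)$.
We do not decide whether the means are bounded there.

\sect{Schur multipliers and transference}

We finally return to the first expansion in (\ref{exp}) and read it as a
martingale decomposition. Complete each reduced word by blanks to an
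infinite sequence. This embeds $\ell_2(G)$ in a tensor product with one
factor for each color. Let $E_k$ be the Schur multiplier which keeps the
entry $(u,v)$ exactly when the two sequences agree in the first $k$
colors. The maps $E_k$ are trace-preserving conditional expectations
onto a decreasing sequence of algebras of block diagonal matrices. On
matrices with zero diagonal, $E_k=\Pi_k$.

Two known results will be used. The first is the noncommutative
Burkholder--Gundy inequality of Pisier and Xu [16]: if $2\leq p<\infty$
and $(d_k)$ is a finite martingale difference sequence, then
\begin{equation}\label{bg}
\Big\|\sum_kd_k\Big\|_p\asymp_p\max\Big\{
\Big\|\Big(\sum_kd_k^*d_k\Big)^{1/2}\Big\|_p,\
\Big\|\Big(\sum_kd_kd_k^*\Big)^{1/2}\Big\|_p\Big\}.
\end{equation}
The second is Macaev's theorem on triangular truncation [7]. Let $\xi$
and $\eta$ be real functions on the sets of rows and columns of a finite
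rectangular matrix. For $1<p<\infty$, the map which keeps the entries
$(i,j)$ with $\xi(i)\leq\eta(j)$ and deletes the others is bounded in the
Schatten $p$-norm by a constant depending only on $p$.

\st{Theorem 7.1}
{\it Let $2\leq r\leq\infty$ and $1<p<\infty$, and let $\varphi_n$ be the
indicator of $(-\infty,n]$. On the Schatten $p$-class over $\ell_2(\F_r)$
we have}
$$
\sup_{n\geq 0}\|M_{\varphi_n}\|_{p,cb}\lesssim_p1 .
$$
\pf
By duality we may assume that $p\geq2$. It suffices to consider a matrix
$X$ with entries in $M_N$, indexed by a finite subset of $G$. The
projection onto the diagonal is contractive and $M_{\varphi_n}$ fixes
diagonal matrices, so we may also assume that $X$ has zero diagonal.

Put $d_k=(E_k-E_{k+1})X$ and $d_k'=H_k^{\varphi_n}d_k$. Only finitely many
of these are nonzero. We have $X=\sum_kd_k$ and, by Proposition 2.2,
$M_{\varphi_n}X=\sum_kd_k'$. Schur multipliers commute, so both $(d_k)$ and
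$(d_k')$, read backwards, are martingale difference sequences.

The first term of the maximum in (\ref{bg}) is the Schatten norm of the
matrix obtained by placing the $d_k$ in a column. Its rows are indexed by
pairs $(k,u)$ and its columns by $v$. Passing from $(d_k)$ to $(d_k')$
keeps exactly the entries with
$$
|u|-2k\leq n-|v| .
$$
This is a single triangular truncation. For the second term we place the
$d_k$ in a row and write the same condition as $|u|\leq n+2k-|v|$. Thus
each term of the maximum increases at most by a factor depending on $p$,
and two applications of (\ref{bg}) finish the proof. \qed

\st{Corollary 7.2} ({\sc Failure of transference})
{\it Let $\Gamma$ be a discrete group containing $\F_2$. Define
$f:\Gamma\to{\bf R}$ by $f(g)=k^{-2}$ if $g\in\F_2$ has length $4^k$ for
some $k\geq1$, and by $f(g)=0$ otherwise. The Schur multiplier with
symbol $f(u^{-1}v)$ is completely bounded on the Schatten $p$-class over
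$\ell_2(\Gamma)$ for all $1<p<\infty$. For $p$ in this range, the Fourier
multiplier with symbol $f$ is bounded on $L_p(\widehat\Gamma)$ only if
$p=2$.}
\pf
Let $\varphi=\sum_{k\geq1}k^{-2}(\varphi_{4^k}-\varphi_{4^k-1})$. By
Theorem 7.1, $M_\varphi$ is completely bounded on the Schatten $p$-class
over $\ell_2(\F_2)$. The Schur multiplier on $\Gamma$ first projects onto
the matrices which are block diagonal with respect to the left cosets
of $\F_2$, and then applies $M_\varphi$ to each block. It is therefore
completely bounded as well.

Suppose that the Fourier multiplier is bounded on $L_p(\widehat\Gamma)$.
Then so is its restriction $T_\varphi$ to $L_p(\widehat{\F}_2)$. Put
$\beta_k(t)=\psi(4^{-k}t)$, with $\psi$ as in Section 6. By
Proposition 3.3 the operators $T_{\beta_k}$ are uniformly bounded. Since
$\psi(1)=1$, we have $T_{\beta_k}T_\varphi=k^{-2}P_{4^k}$. Theorem 6.2 now
shows that the sequence $k^{-2}4^{k\sigma(p)}$ is bounded, which forces
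$p=2$. \qed

{\it Remark.}
Nonamenable groups without nonabelian free subgroups are not covered by
this argument.

\begin{center}{\sc References}\end{center}
\noindent
[1] {\sc J.~Bergh, J.~L\"ofstr\"om}, {\it Interpolation Spaces},
Springer, Berlin, 1976.\\[3pt]
{[2]} {\sc M.~Bo\.zejko, G.~Fendler}, Herz--Schur multipliers and completely
bounded multipliers of the Fourier algebra of a locally compact group,
{\it Boll. Un. Mat. Ital. A} (6) {\bf 3} (1984), 297--302.\\[3pt]
{[3]} {\sc M.~Bo\.zejko, G.~Fendler}, A note on certain partial sum
operators, {\it Banach Center Publ.} {\bf 73} (2006), 117--125.\\[3pt]
{[4]} {\sc M.~Caspers, M.~de la Salle}, Schur and Fourier multipliers of an
amenable group acting on non-commutative $L^p$-spaces, {\it Trans. Amer.
Math. Soc.} {\bf 367} (2015), 6997--7013.\\[3pt]
{[5]} {\sc T.~Fack, H.~Kosaki}, Generalized $s$-numbers of $\tau$-measurable
operators, {\it Pacific J. Math.} {\bf 123} (1986), 269--300.\\[3pt]
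{[6]} {\sc C.~Fefferman}, The multiplier problem for the ball, {\it Ann. of
Math.} {\bf 94} (1971), 330--336.\\[3pt]
{[7]} {\sc I.~C.~Gohberg, M.~G.~Krein}, {\it Theory and Applications of
Volterra Operators in Hilbert Space}, AMS, Providence, 1970.\\[3pt]
{[8]} {\sc U.~Haagerup}, An example of a non nuclear $C^*$-algebra which has
the metric approximation property, {\it Invent. Math.} {\bf 50} (1979),
279--293.\\[3pt]
{[9]} {\sc U.~Haagerup, T.~Steenstrup, R.~Szwarc}, Schur multipliers and
spherical functions on homogeneous trees, {\it Internat. J. Math.}
{\bf 21} (2010), 1337--1382.\\[3pt]
{[10]} {\sc T.~Kaluza}, \"Uber die Koeffizienten reziproker Potenzreihen,
{\it Math. Z.} {\bf 28} (1928), 161--170.\\[3pt]
{[11]} {\sc H.~Kesten}, Symmetric random walks on groups, {\it Trans. Amer.
Math. Soc.} {\bf 92} (1959), 336--354.\\[3pt]
{[12]} {\sc R.~Lenczewski}, Filtered random variables, bialgebras and
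convolutions, {\it J. Math. Phys.} {\bf 42} (2001), 5876--5903.\\[3pt]
{[13]} {\sc T.~Mei, \'E.~Ricard}, Free Hilbert transforms, {\it Duke Math.
J.} {\bf 166} (2017), 2153--2182.\\[3pt]
{[14]} {\sc T.~Mei, M.~de la Salle}, Complete boundedness of heat semigroups
on the von Neumann algebra of hyperbolic groups, {\it Trans. Amer. Math.
Soc.} {\bf 369} (2017), 5601--5622.\\[3pt]
{[15]} {\sc S.~Neuwirth, \'E.~Ricard}, Transfer of Fourier multipliers into
Schur multipliers and sumsets in a discrete group, {\it Canad. J. Math.}
{\bf 63} (2011), 1161--1187.\\[3pt]
{[16]} {\sc G.~Pisier, Q.~Xu}, Non-commutative martingale inequalities,
{\it Commun. Math. Phys.} {\bf 189} (1997), 667--698.\\[3pt]
{[17]} {\sc \'E.~Ricard, Q.~Xu}, Khintchine type inequalities for reduced
free products and applications, {\it J. Reine Angew. Math.} {\bf 599}
(2006), 27--59.\\[3pt]
{[18]} {\sc C.~D.~Sogge}, Concerning the $L^p$ norm of spectral clusters for
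second-order elliptic operators on compact manifolds, {\it J. Funct.
Anal.} {\bf 77} (1988), 123--138.
\end{document}
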